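\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Th]{Remark}
\newtheorem{Example}[Th]{Example}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\ent}{\mathsf{H}}
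\newcommand{\ov}{\overline}
\newcommand{\vep}{\varepsilon}

\title{On uniformly recurrent multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every uniformly recurrent multiplicative function $f:\N\to\C$ agrees with a Dirichlet character away from finitely many primes. Kasjan, Klurman and Lema\'nczyk obtained this conclusion for Toeplitz functions. It is enough that $f$ coincides with a nonzero uniformly recurrent sequence outside a set of logarithmic density zero. We also determine all multiplicative functions bounded by~$1$ whose subshift is minimal, and all those whose subshift is uniquely ergodic. In particular, the Liouville subshift is not minimal. The results are unconditional. The main step shows that every unimodular multiplicative function is close to~$1$ on arbitrarily long runs of consecutive terms of one fixed arithmetic progression.
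\end{abstract}

\section*{Introduction}
\subsection{Multiplicative functions and recurrence}
All multiplicative functions in this paper satisfy $f(1)=1$. We write $\cm$ for the class of those with values in the closed unit disc $\U$, and $\T$ for the unit circle.

Apart from degenerate cases, a multiplicative function which behaves regularly under the shift $n\mapsto n+1$ is expected to come from a Dirichlet character. Theorems of this kind are known for periodic sequences \cite{Le-Wo}, Bohr almost periodic sequences \cite{dB}, automatic sequences \cite{Kl-Ku,Ko,Ko-Le-Mu} and generalised polynomials \cite{Ko2}. The closest result to ours is due to Kasjan, Klurman and Lema\'nczyk. Recall that $f$ is \emph{Toeplitz} if for each $a$ there is $q$ with $f(a+qn)=f(a)$ for all $n\ge0$. By \cite[Theorem~0.1]{KKL}, a multiplicative $f:\N\to\C$ is Toeplitz exactly when, for some Dirichlet character $\chi$ and some finite set $F$ of primes,
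\beq\label{exact}
f(p^k)=\chi(p^k)\quad\text{for all }p\notin F\text{ and }k\ge1.
\eeq

In dynamics, Toeplitz sequences are a special class of uniformly recurrent ones. A subset of $\N$ is \emph{syndetic} if it is infinite and has bounded gaps, and $f$ is \emph{uniformly recurrent} if for each $L$ the set
$$\{n\colon f(n+j)=f(j)\text{ for }1\le j\le L\}$$
is syndetic. Over a finite alphabet, these are precisely the sequences which generate minimal subshifts.

The earlier methods do not reach this class. The proof in \cite{KKL} starts from an infinite progression on which $f$ is constant, and a uniformly recurrent sequence need not have one. Lower bounds for the block growth of multiplicative functions \cite{Fr-Ho1,Fr-Ho2,MRTTZ} do not help either, since minimal subshifts can have positive entropy. The Chowla conjecture implies that the Liouville function $\lambda$ is not uniformly recurrent, but we have not found an unconditional proof even of this case in the literature.

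\subsection{Main aim of the paper}
We classify the uniformly recurrent multiplicative functions and then place minimality and unique ergodicity among the classes studied in \cite{KKL}. Put $\|f\|_B=\limsup_N\frac1N\sum_{n\le N}|f(n)|$. For $f\in\cm$ with $\|f\|_B>0$ the outcome is\footnote{A sequence is \emph{Besicovitch rationally almost periodic} if it is a limit of periodic sequences in $\|\cdot\|_B$. It is \emph{Weyl rationally almost periodic} if it is such a limit in the seminorm $\limsup_N\sup_M\frac1N\sum_{M<n\le M+N}|f(n)|$.}
\beq\label{map}
\begin{array}{c}
\text{Toeplitz}=\text{uniformly recurrent}\subsetneq\text{minimal}=\text{uniquely ergodic}\\
=\text{Weyl rationally almost periodic}\\
\subsetneq\text{Besicovitch rationally almost periodic}.
\end{array}
\eeq

\subsubsection{Uniformly recurrent functions}
Call a subset of $\N$ \emph{negligible} if it has logarithmic density zero, and \emph{almost syndetic} if its union with some negligible set is syndetic. Our main result needs neither boundedness nor complete multiplicativity.

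\begin{Th}\label{t:main}
For a multiplicative function $f:\N\to\C$, the following are equivalent:
\begin{enumerate}[(a)]
\item $f$ is uniformly recurrent;
\item $f$ agrees outside a negligible set with a nonzero uniformly recurrent sequence;
\item for each $q\in\N$, the set $\{n\colon f(qn+1)=1\}$ is almost syndetic;
\item $f$ is Toeplitz;
\item \eqref{exact} holds for some Dirichlet character $\chi$ and finite set $F$ of primes.
\end{enumerate}
\end{Th}

The equivalence of (d) and (e) is the theorem of \cite{KKL}. The new assertion is that each of (a), (b), (c) implies them.

\subsubsection{Minimal and uniquely ergodic subshifts}
When $f$ takes infinitely many values, it is natural to allow approximate returns. Call a sequence $f$ \emph{minimal} if for all $L$ and $\vep>0$ the set
$$\{n\colon |f(n+j)-f(j)|<\vep\text{ for }1\le j\le L\}$$
is syndetic. For $f\in\cm$, let $X_f\subset\U^{\N}$ be the orbit closure of $f$ under the left shift $S$. By Birkhoff's classical criterion, $f$ is minimal if and only if the system $(X_f,S)$ is minimal.

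\begin{Th}\label{t:min}
For a multiplicative function $f:\N\to\C$, the following are equivalent:
\begin{enumerate}[(a)]
\item $f$ is minimal;
\item $f$ agrees outside a negligible set with a nonzero minimal sequence;
\item for all $q\in\N$ and $\vep>0$, the set $\{n\colon |f(qn+1)-1|<\vep\}$ is almost syndetic;
\item for all $a\in\N$ and $\vep>0$ there is $q$ with $|f(a+qn)-f(a)|<\vep$ for all $n\ge0$;
\item for some Dirichlet character $\chi$ and finite set $F$ of primes,
\beq\label{series}
\sum_{p\notin F}\ \sup_{k\ge1}|f(p^k)-\chi(p^k)|<\infty.
\eeq
\end{enumerate}
\end{Th}

\begin{Th}\label{t:ue}
Let $f\in\cm$. If $\|f\|_B=0$, then $X_f$ is uniquely ergodic and not minimal. If $\|f\|_B>0$, then the following are equivalent: $X_f$ is uniquely ergodic; $X_f$ is minimal; $f$ is Weyl rationally almost periodic; \eqref{series} holds for some $\chi$ and some finite $F$.
\end{Th}

The function $\prod_{p\mid n}(1-p^{-2})$ and the indicator of the squarefree numbers show that the two inclusions in \eqref{map} are strict.

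\subsubsection{Long runs along a fixed progression}
The first two theorems come from a property shared by all unimodular multiplicative functions, pretentious or not. Its point is that $q$ does not depend on $L$.

\begin{Th}\label{t:runs}
Let $f:\N\to\T$ be multiplicative and let $\vep>0$. There is $q\in\N$ such that, for every $L$, the set
$$\{n\colon |f(q(n+j)+1)-1|<\vep\text{ for }1\le j\le L\}$$
has positive upper logarithmic density.
\end{Th}

\begin{Cor}\label{c:liouville}
The Liouville subshift is not minimal. Moreover, for some $q$, the sequence $(\lambda(qn+1))_n$ has arbitrarily long runs of each sign.
\end{Cor}

One cannot take $q=1$ in Theorem~\ref{t:runs}: consider the completely multiplicative function which equals $1$ at $3$ and the Legendre symbol modulo $3$ at the other primes. For $\lambda$, the Chowla conjecture predicts $q=1$; our proof gives no bound for $q$. The same proof yields a statement about arbitrary colourings.

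\begin{Th}\label{t:col}
For every finite colouring of $\N$ there is $q$ such that, for every $L$, some set $\{d(q(n+j)+1)\colon1\le j\le L\}$ with $d,n\in\N$ is monochromatic.
\end{Th}

\subsection{The method and its sources}
The proof of Theorem~\ref{t:runs} has two parts. In Section~\ref{s:odometer} we find, in the orbit closure of $f$ and up to a constant factor, sequences $(\Psi(r+j))_j$ with $\Psi$ a measurable function on the profinite integers. They come from the extreme points of a convex set of distributions. In Section~\ref{s:runs} we dilate $\Psi$ by a random profinite integer. This changes one letter of a word while keeping the others, and so a run can be built one letter at a time.

The first part uses Tao's entropy decrement argument \cite{Ta}, in the conditional form of Tao and Ter\"av\"ainen \cite{Ta-Te}. The idea of combining it with averages along primes and with nilfactors is due to Frantzikinakis and Host \cite{Fr-Ho1,Fr-Ho2}. Our use of the Chinese remainder theorem is a version of the rotation trick of Klurman, Mangerel, Pohoata and Ter\"av\"ainen \cite{KMPT}. A series like \eqref{series} already appears in de Bruijn's work \cite{dB}.

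\section{Notation and elementary lemmas}\label{s:prelim}
Let $\Zh=\prod_p\Z_p$, with Haar probability measure $\m$, group of units $\Zh^\times$ and $p$-adic valuations $\nu_p$. A \emph{class} of modulus $q$ is a set $a+q\Zh$. A positive integer is \emph{$y$-smooth} if all its prime factors are $\le y$, and \emph{$y$-rough} if all are $>y$. The $y$-smooth part of $r\in\Zh$ is $\prod_{p\le y}p^{\nu_p(r)}$.

For a multiplicative function $\theta$ with values in $\U$ or in $\T^2$, put
$$\Gamma(\theta)=\bigcap_y\ov{\{\theta(n)\colon n\text{ is $y$-rough}\}}.$$
Any $\zeta_1,\dots,\zeta_L\in\Gamma(\theta)$ can be approximated by $\theta(m_1),\dots,\theta(m_L)$, where the $m_j$ are pairwise coprime and as rough as we wish. Hence $\Gamma(\theta)$ is a compact semigroup containing the identity. For values in $\T^2$, it is therefore a group. By compactness, the values of $\theta$ at $y$-rough numbers lie in any given neighbourhood of $\Gamma(\theta)$ once $y$ is large.

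\begin{Lemma}\label{l:crt}
Let $n_1<\dots<n_L$ be positive integers, let $m_1,\dots,m_L$ be pairwise coprime and $n_L$-rough, and let $y\ge\max(n_L,m_1,\dots,m_L)$. There is a class $C\subset(n_L!)^2\Zh$ of $y$-smooth modulus such that, for all $r\in C$ and all $j$, the $y$-smooth part of $r+n_j$ is $n_jm_j$.
\end{Lemma}
\begin{proof}
Require $r\equiv0\bmod(n_L!)^2$. If $p^k\|m_j$ with $k\ge1$, require $r+n_j\equiv p^k\bmod p^{k+1}$. For the remaining primes $p\in(n_L,y]$, require $p\mid r$.
\end{proof}

\begin{Lemma}\label{l:series}
Let $\theta:\N\to\C$ be multiplicative. Then $\sup\{|\theta(n)-1|\colon n\text{ is $y$-rough}\}$ tends to $0$ as $y\to\infty$ if and only if $\sum_{p>y}\sup_k|\theta(p^k)-1|<\infty$ for some $y$.
\end{Lemma}
\begin{proof}
Sufficiency is clear. Conversely, suppose $|\theta(n)-1|<1/2$ for all $y$-rough $n$. On these numbers the principal logarithm of $\theta$ is bounded, and it is additive on coprime pairs. So for any exponents $k_p$, all finite subsums of $\sum_{p>y}\log\theta(p^{k_p})$ are bounded by an absolute constant. Splitting by the signs of the real and imaginary parts, we bound $\sum_{p>y}|\log\theta(p^{k_p})|$ by an absolute constant too.
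\end{proof}

The next fact is classical \cite{Go}. We include a proof because our sequences may be unbounded.

\begin{Lemma}\label{l:power}
Let $S$ be a continuous self-map of a topological space and let $g$ be a point. Suppose that $R_V=\{n\in\N\colon S^ng\in V\}$ is syndetic for each open $V\ni g$. Then so is $R_V\cap q\N$, for each $q$.
\end{Lemma}
\begin{proof}
Let $A\subset\Z/q\Z$ be the intersection of all the sets $R_V\bmod q$. It equals $R_V\bmod q$ for all sufficiently small $V$. If $n\in R_V$, then $n+R_{S^{-n}V}\subset R_V$. So $A$ is closed under addition and is a group. For small $V$ and each $a\in A$, choose $n_a\in R_V$ with $n_a\equiv-a$, and put $V'=V\cap\bigcap_aS^{-n_a}V$. Every $n\in R_{V'}$ satisfies $n+n_a\in R_V\cap q\N$ for some $a$.
\end{proof}

\section{Odometers in systems stable under dilations}\label{s:odometer}
\subsection{Stable families}
A nonempty family $\cg$ of functions $\N\to\U$ is \emph{stable} if for each $g\in\cg$ and each prime $p$ there is $g'\in\cg$ with $g'(n)=g(pn)$ whenever $p\nmid n$. It is \emph{circular} if its members take values in $\T$, it is closed under multiplication by constants from $\T$, and there are functions $b_p:\{0,1,\dots\}\to\T$ with $b_p(0)=1$ such that
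$$n\mapsto g(pn)\,b_p(\nu_p(n))$$
belongs to $\cg$ for all $g\in\cg$ and all $p$. Circular families are stable.

\begin{Example}\label{e:families}
(i) For $f\in\cm$, the family $\{cf\colon c\in\U\}$ is stable.

(ii) For multiplicative $f:\N\to\T$, the family $\{cf\colon c\in\T\}$ is circular, with $b_p(k)=f(p)f(p^k)/f(p^{k+1})$.

(iii) For any $\gamma:\N\to\T$, the family of functions $n\mapsto c\gamma(dn)$, with $c\in\T$ and $d\in\N$, is circular with $b_p\equiv1$.
\end{Example}

Fix a stable family $\cg$ and extend its members to $\Z$ by zero. On $\Omega=\U^{\Z}\times\Zh$ consider $T(x,r)=(Sx,r+1)$. For $B\subset\Omega$, put
$$N(B)=\{n\in\N\colon(S^ng,n)\in B\text{ for some }g\in\cg\}.$$
Let $\cx$ be the set of points of $\Omega$ such that $N(B)$ is non-negligible for every neighbourhood $B$ of the point. It is compact and $T\cx=\cx$. A finite covering argument shows that
\beq\label{meets}
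\text{a compact set $B$ with $N(B)$ non-negligible meets }\cx.
\eeq
In particular, $\cx\ne\emptyset$. Under any $T$-invariant probability measure, $r$ has law $\m$.

\begin{Lemma}\label{l:dil}
If $(x,pr)\in\cx$, then there is $(x',r)\in\cx$ with $x'(j)=x(pj)$ whenever $p\nmid r+j$. If $\cg$ is circular, we can have $x'(j)=x(pj)b_p(\nu_p(r+j))$ whenever $\nu_p(r+j)<\infty$.
\end{Lemma}
\begin{proof}
Let $B_i$ be the compact set of $(x',r')$ such that $r'\equiv r\bmod i!$ and the required identities with $|j|\le i$ hold with error at most $1/i$. If $n$ is large and $(S^ng,n)$ is close enough to $(x,pr)$, then $p\mid n$ and $(S^{n/p}g',n/p)\in B_i$. Here $g'$ is the member of $\cg$ provided by the relevant definition. By \eqref{meets}, each $B_i$ meets $\cx$. These sets decrease, so their intersection meets $\cx$.
\end{proof}

Let $\cf$ be the set of measurable $\Psi:\Zh\to\U$ such that
$$\big((\Psi(r+j))_{j\in\Z},\,r\big)\in\cx\quad\text{for $\m$-a.e. }r.$$
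Let $\cc$ be the set of laws of $(x(0),r)$ under the $T$-invariant probability measures on $\cx$. It is a compact convex set of measures on $\U\times\Zh$. The purpose of this section is the following result.

\begin{Prop}\label{p:extreme}
Every extreme point of $\cc$ is the law of $(\Psi(r),r)$ under $\m$ for some $\Psi\in\cf$.
\end{Prop}

\subsection{Entropy decrement and other tools}
We need the entropy decrement argument for an arbitrary invariant measure, so we give its proof.

\begin{Lemma}\label{l:entropy}
Let $\mu$ be a $T$-invariant probability measure on $\Omega$, let $\xi$ be a Borel function on $\Omega$ with finitely many values, and let $M\in\N$. Let $\delta_p$ be the total variation distance between the laws of $(\xi\circ T^i)_{0\le i<Mp}$ under $\mu$ and under $\mu$ conditioned on $p\mid r$. Then $\sum_p\delta_p^2/p<\infty$.
\end{Lemma}
\begin{proof}
Write $\ent$ for entropy and $\mathsf I$ for mutual information. Put
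$$N_k=(M+1)2^{k+1},\quad \Xi_k=(\xi\circ T^i)_{0\le i<N_k},\quad R_k=(r\bmod p)_{p\le2^k},$$
and $h_k=\ent(\Xi_k|R_k)/N_k$. The partition given by $R_{k+1}$ is $T$-invariant, so $\ent(\Xi_{k+1}|R_{k+1})\le2\ent(\Xi_k|R_{k+1})$. As the residues $r\bmod p$ are independent,
\begin{align*}
N_k(h_k-h_{k+1})&\ge\ent(\Xi_k|R_k)-\ent(\Xi_k|R_{k+1})\\
&=\ent(R_{k+1}|R_k)-\ent(R_{k+1}|R_k,\Xi_k)\ge\sum_{2^k<p\le2^{k+1}}\mathsf I(\Xi_k;r\bmod p).
\end{align*}
Now $\mathsf I(\Xi_k;r\bmod p)$ is the average over $0\le a<p$ of the relative entropy of the law of $\Xi_k$ given $p\mid r+a$ with respect to its unconditional law. Restrict both laws to the indices $a\le i<a+Mp$. By invariance and Pinsker's inequality, each relative entropy is at least $2\delta_p^2$. Since $N_k\le2(M+1)p$, summation over $k$ proves the lemma.
\end{proof}

We use four known theorems. In the first two, $(\cx,\mu,T)$ is any ergodic system and $f_0,\dots,f_k\in L^\infty(\mu)$.

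\begin{enumerate}[(A)]
\item (Host and Kra \cite{Ho-Kr}.) The averages $\frac1N\sum_{n\le N}\int\prod_jf_j\circ T^{jn}\,d\mu$ converge. There is a factor $Z$ such that, for every $k$, the limit is unchanged when each $f_j$ is replaced by $\E(f_j|Z)$. It contains the Kronecker factor, and it is generated by an increasing sequence of factors which are inverse limits of ergodic nilsystems.

\item (Frantzikinakis, Host and Kra \cite[Proposition~3.6]{FHK}, based on work of Green, Tao and Ziegler.) Let $W=\prod_{p<w}p$, and let $\Lambda'$ equal $\log$ on the primes and $0$ elsewhere. Then
$$\frac1N\sum_{n\le N}\Big(\frac{\varphi(W)}W\Lambda'(Wn+1)-1\Big)\int\prod_jf_j\circ T^{j(Wn+1)}\,d\mu$$
tends to $0$ as $N\to\infty$ and then $w\to\infty$.

\item (Leibman \cite{Le}.) An orbit closure of a finitely generated abelian group of translations of a nilmanifold is a subnilmanifold, that is, a closed orbit of a closed subgroup $H$. The action on it is minimal and uniquely ergodic, and the invariant measure is $H$-invariant. In particular, ergodic nilsystems are minimal and uniquely ergodic.

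\item (Glasner, Huang, Shao, Weiss and Ye \cite[Theorem~D]{GHSWY}.\footnote{For nilsystems, which is the case we need, this also follows from the earlier result of Frantzikinakis \cite[Corollary~6.5]{Fr}.}) Let $R$ be a homeomorphism of a compact metric space such that $R^q$ is minimal, and let $k\in\N$. Then there are a point $y$ and integers $v_i\equiv1\bmod q$ with $R^{jv_i}y\to y$ for $1\le j\le k$.
\end{enumerate}

Recall also that if joinings of fixed measures converge weakly, then the integrals of tensor products of bounded measurable functions converge.

\subsection{Proof of Proposition~\ref{p:extreme}}
Let $\kappa$ be an extreme point of $\cc$. The invariant measures inducing $\kappa$ form a closed face, so one of them, say $\mu$, is ergodic. It suffices to show that $x(0)$ is $\mu$-a.e.\ a function $\Psi(r)$, since then $x(j)=\Psi(r+j)$ a.e.\ by invariance.

Let $Z$ be the factor from (A). The coordinate $r$ is $Z$-measurable. Let $\mu_z$ be the conditional law of $x(0)$ given $z\in Z$. Choose a measurable $G:Z\times[0,1]\to\U$ such that $G(z,\cdot)$ sends Lebesgue measure to $\mu_z$. Fix $\vep>0$. There are a factor $z\mapsto y$ onto an ergodic nilsystem $Y$ and a continuous $\Phi:Y\times[0,1]\to\C$ such that
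\beq\label{approx}
\iint|G(z,t)-\Phi(y,t)|\,d\mu\,dt<\vep.
\eeq
Let $K$ be the number of connected components of $Y$, and let $M\ge2$ be a multiple of $K$. In the end $M$ will tend to infinity while $Y$, $\Phi$ and $K$ stay fixed. We write points of $\cx^M$ as $(\omega_j)_{0\le j<M}$, where $\omega_j=(x_j,r_j)$ has images $z_j\in Z$ and $y_j\in Y$.

\medskip\noindent
{\bf Step 1.} \emph{A joining carried by the words of $\cx$.}
Let $\Delta_v$ be the law of $(T^{jv}\omega)_{0\le j<M}$ under $\mu$. By (A), the limits
$$\sigma_q=\lim_{N\to\infty}\frac1N\sum_{n\le N}\Delta_{qn+1}$$
exist. Put $\cl=\{((x(j))_{0\le j<M},r)\colon(x,r)\in\cx\}$, a compact set. Define continuous functions on $\cx^M$ by
$$\phi_k=\min\big\{\max_j|x_j(0)-x'(j)|\colon(x',r')\in\cx,\ r'\equiv r_0\bmod k!\big\}$$
and $\psi_k=\phi_k\cdot\mathbf 1_{r_1\equiv r_0+1\bmod k!}$. The functions $\phi_k$ increase with $k$ and are bounded by~$2$.

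Let $p\equiv1\bmod k!$ and $\omega=(x,r)$ with $p\mid r$. By Lemma~\ref{l:dil}, $\phi_k$ vanishes at $(T^{jp}\omega)_j$ unless $p\mid r/p+j$ for some $0\le j<M$. Given $p\mid r$, this exception has probability at most $M/p$. Apply Lemma~\ref{l:entropy} to the function $\xi$ which records $r\bmod k!$ and the cell containing $x(0)$ in a finite partition of $\U$ into sets of diameter at most $\eta$. Since $\phi_k$ is $1$-Lipschitz in $(x_j(0))_j$, we get
$$\int\psi_k\,d\Delta_p\le2M/p+2\eta+2\delta_p.$$
For $p\not\equiv1\bmod k!$ the integral is zero. Thus, for every $\eta>0$, the primes with $\int\psi_k\,d\Delta_p>3\eta$ have a convergent sum of reciprocals. By partial summation, for each fixed $W$,
$$\liminf_{N\to\infty}\frac1N\sum_{n\le N}\Lambda'(Wn+1)\int\psi_k\,d\Delta_{Wn+1}=0.$$
By the Stone--Weierstrass theorem, (B) applies to $\psi_k$ and gives $\int\psi_k\,d\sigma_W\to0$ as $w\to\infty$. For $q=\operatorname{lcm}(W,k!)$, we have
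$$\int\phi_k\,d\sigma_q=\frac qW\int\psi_k\,d\sigma_W\le k!\int\psi_k\,d\sigma_W.$$
So there are multiples $q_k$ of $k!$ with $\int\phi_k\,d\sigma_{q_k}<1/k$. Let $\sigma$ be a weak limit point of $(\sigma_{q_k})$. Every $\phi_k$ vanishes $\sigma$-a.e., and therefore
\beq\label{words}
r_j=r_0+j\quad\text{and}\quad\big((x_j(0))_j,r_0\big)\in\cl\qquad\sigma\text{-a.e.}
\eeq

\noindent
{\bf Step 2.} \emph{Coupling the fibres over $Z$.}
By (A), each $\sigma_q$ satisfies $\int\bigotimes f_j\,d\sigma_q=\int\bigotimes\E(f_j|Z)\,d\sigma_q$. The same is then true of $\sigma$. Hence, given $(z_j)_j$, the vector $(x_j(0))_j$ has law $\bigotimes_j\mu_{z_j}$. As $\cl$ is closed, \eqref{words} shows that $\cl$ contains $\prod_j\operatorname{supp}\mu_{z_j}\times\{r_0\}$ almost surely. Consequently,
\beq\label{coupled}
\big((G(z_j,t))_j,r_0\big)\in\cl\qquad\sigma\otimes\mathrm{Leb}\text{-a.e.}
\eeq

\noindent
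{\bf Step 3.} \emph{There is a probability measure $\sigma'\ll\sigma$, with all marginals equal to $\mu$, such that $\sigma'$-a.e.}
\beq\label{close}
|\Phi(y_{iK},t)-\Phi(y_0,t)|\le\vep\qquad(0\le i<M/K,\ 0\le t\le1).
\eeq
On $Y^M$ consider the commuting translations $\tau_1=T\times\dots\times T$ and $\tau_2=\mathrm{Id}\times T\times\dots\times T^{M-1}$. Put
$$N_q=\ov{\{(T^{jv}y)_{0\le j<M}\colon y\in Y,\ v\equiv1\bmod q\}}.$$
Since $Y$ is minimal, $N_q$ is an orbit closure for $\langle\tau_1,\tau_2^q\rangle$. By (C), this action is minimal, and its only invariant measure is the image of $\sigma_q$. The sets $\tau_2^iN_q$, $0\le i<q$, cover $N_1$ and are pairwise equal or disjoint. So $N_q$ is a union of components of the compact manifold $N_1$, and the image of $\sigma_q$ is the normalised restriction to $N_q$ of the Haar measure of $N_1$.

We have $N_{q'}\subset N_q$ if $q\mid q'$. As $N_1$ has finitely many components, there is $q_*$ with $N_q=N_{q_*}$ for all multiples $q$ of $q_*$. It follows that the image $\sigma_Y$ of $\sigma$ is the normalised restriction of the Haar measure of $N_1$ to $N_{q_*}$.

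The map $T^K$ is minimal on each component of $Y$. By connectedness, so are all its positive powers. Applying (D) to $T^K$, we see that the compact set
$$P=\{(y_j)\in N_{q_*}\colon y_0=y_K=\dots=y_{M-K}\}$$
is nonempty. It carries a $\tau_1$-invariant probability measure $\alpha$. The marginals of $\alpha$ are $T$-invariant, so they all equal the Haar measure of $Y$.

Let $H$ be the group given by (C) for $N_1$. Take an absolutely continuous probability measure on $H$, supported in a small connected neighbourhood of the identity, and let $\alpha'$ be its convolution with $\alpha$. Then $\alpha'$ is supported on $N_{q_*}$, and $\alpha'\ll\sigma_Y$ because $H$ is transitive on $N_1$. Its marginals are still Haar measure, because $H$ acts on each coordinate by translations. If the neighbourhood is small enough, \eqref{close} holds $\alpha'$-a.e.

Let $\sigma'$ have density $\frac{d\alpha'}{d\sigma_Y}(y_0,\dots,y_{M-1})$ with respect to $\sigma$. It remains to compute its marginals. Under $\Delta_v$, every $y_i$ is a function of $y_j$. Hence, for bounded measurable $h$ and $g_i$,
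$$\int h(\omega_j)\prod_ig_i(y_i)\,d\Delta_v=\int\E(h|Y)(y_j)\prod_ig_i(y_i)\,d\Delta_v.$$
This identity passes to $\sigma$, and so $\E_\sigma(h(\omega_j)\,|\,y_0,\dots,y_{M-1})=\E(h|Y)(y_j)$. Therefore $\int h(\omega_j)\,d\sigma'=\int\E(h|Y)(y_j)\,d\alpha'=\int h\,d\mu$.

\medskip\noindent
{\bf Step 4.} \emph{Use of extremality.}
Under $\sigma'\otimes\mathrm{Leb}$, put $\xi_j=G(z_j,t)$. Each pair $(\xi_j,r_0+j)$ has law $\kappa$. By \eqref{approx} and \eqref{close},
\beq\label{three}
\E|\xi_{iK}-\xi_0|\le3\vep\qquad(0\le i<M/K).
\eeq
Consider the random measure $\kappa_M=\frac1M\sum_{j<M}\delta_{(\xi_j,r_0+j)}$, whose expectation is $\kappa$. By \eqref{coupled}, it comes from an orbit segment of length $M$ in $\cx$. So its distance from $\cc$, in a metric for the weak topology, tends to zero uniformly as $M\to\infty$. Any limit law of $\kappa_M$ is thus a probability measure on $\cc$ with barycentre $\kappa$. Since $\kappa$ is extreme, $\kappa_M\to\kappa$ in probability.

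Put $\Psi^{(K)}(r)=\E_\mu(x(0)\,|\,r\bmod K)$. Testing the convergence against the continuous functions $(\xi,s)\mapsto\xi\mathbf 1_{s\equiv a\bmod K}$ gives
$$\E\Big|\frac KM\sum_{i<M/K}\xi_{iK}-\Psi^{(K)}(r_0)\Big|\to0.$$
With \eqref{three}, this yields $\int|x(0)-\Psi^{(K)}(r)|\,d\mu\le3\vep$. As $\vep$ was arbitrary, $x(0)$ is a.e.\ a function of $r$. \qed

\section{Long runs -- proofs of Theorems~\ref{t:runs} and~\ref{t:col}}\label{s:runs}
In this section $\cg$ is circular. Then $\cx\subset\T^{\Z}\times\Zh$, and $\cx$ is invariant under $(x,r)\mapsto(cx,r)$ for all $c\in\T$.

\subsection{Dilations by profinite integers}
For squarefree $d\in\N$, $v\in d\Zh^\times$ and $\Psi\in\cf$, put
$$\beta_d(r)=\prod_{p\mid d}b_p(\nu_p(r)),\qquad\Psi_v(r)=\Psi(vr)\beta_d(r).$$
Both functions are defined a.e., and $\beta_d$ is also a multiplicative function on $\N$. If $r$ is coprime to $d$, then $\beta_d(r)=1$.

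\begin{Lemma}\label{l:closed}
We have $\Psi_v\in\cf$.
\end{Lemma}
\begin{proof}
For $v$ prime this is Lemma~\ref{l:dil}. By composition, it remains to treat a unit $v=u$. Since $\cx$ is closed, $\cf$ is closed in $L^1(\m)$. So it is enough to approximate $\Psi_u$ by functions $\Psi_p$.

Choose a function $\Psi'$ of $r\bmod q$ such that $h=|\Psi-\Psi'|$ has integral less than $\vep$. For $p\equiv u\bmod q$,
$$\|\Psi_p-\Psi_u\|_1\le\frac2p+p\int_{p\Zh}h\,d\m+\int h\,d\m.$$
The functions $p\mathbf 1_{p\Zh}-1$ are orthogonal, with squared norms $p-1$. Bessel's inequality gives
$$\sum_p\frac1{p-1}\Big|p\int_{p\Zh}h\,d\m-\int h\,d\m\Big|^2<\infty.$$
The sum of $1/p$ over $p\equiv u\bmod q$ diverges, so some such $p$ satisfies $\|\Psi_p-\Psi_u\|_1<3\vep$.
\end{proof}

\subsection{Changing one letter at a time}
Call a closed set $A\subset\T$ \emph{attainable} if $x(q\Z)\subset A$ for some $q\in\N$ and $(x,r)\in\cx$. By compactness and invariance, it is enough to have a single $q$ such that, for every $L$, some point of $\cx$ takes values in $A$ on an $L$-term progression of difference $q$. We write $A^\eta$ for the set of points of $\T$ at distance at most $\eta$ from $A$.

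\begin{Prop}\label{p:split}
Let $A_1,A_2\subset\T$ be closed and let $\eta>0$. If $A_1\cup A_2$ is attainable, then $A_1^\eta$ or $A_2^\eta$ is attainable.
\end{Prop}

The proof occupies the rest of this subsection. Assume that $A_1\cup A_2$ is attainable and $A_2^\eta$ is not. For some class $C_0$, of modulus $q_0$ say, the set of $(x,r)\in\cx$ with $x(j)\in A_1\cup A_2$ whenever $r+j\in C_0$ is nonempty. It is closed and invariant. So the members of $\cc$ which vanish on $(\U\setminus(A_1\cup A_2))\times C_0$ form a nonempty closed face. Applying Proposition~\ref{p:extreme} to an extreme point of this face, we fix $\Psi\in\cf$ with
\beq\label{inA}
\Psi(r)\in A_1\cup A_2\quad\text{for a.e. }r\in C_0.
\eeq
Let $\mathcal V$ be the set of $v\equiv1\bmod q_0$ which lie in $e\Zh^\times$ for some squarefree $e$. Note that $vC_0\subset C_0$ for $v\in\mathcal V$. Call a squarefree number $d$ \emph{thin} if $\sum_{p\mid d}1/p\le1/2$.

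\begin{Lemma}\label{l:delta}
Let $C\subset C_0$ be a class of modulus $M$. There is $\delta>0$ such that, for all $v\in\mathcal V$ and all thin $d$ coprime to $M$,
\beq\label{delta}
\m\big(\{r\in C\colon\Psi(vr)\beta_d(r)\in A_1^\eta\}\big)\ge\delta.
\eeq
\end{Lemma}
\begin{proof}
Suppose that the measure in \eqref{delta} tends to zero along pairs $(v_i,d_i)$, where $v_i\in e_i\Zh^\times$. Pass to a subsequence along which, for each $p$, the truth of $p\mid e_i$ and of $p\mid d_i$ is eventually constant. Then there is a multiplicative $\theta:\N\to\T^2$ such that, for each $y$ and all large $i$, the pair $(\beta_{e_i},\beta_{d_i})$ equals $\theta$ on the $y$-smooth numbers. We use the maximum distance on $\T^2$.

Choose an integer $y_0\ge M$ such that $\theta(n)$ is within $\eta/4$ of the group $\Gamma(\theta)$ for every $y_0$-rough $n$. Choose $a\in C\cap\N$ not divisible by any prime $p\le y_0$ with $p\nmid M$. If $s$ is the $y_0$-smooth part of $a$, then $\theta(s)=(c_0,1)$ for some $c_0\in\T$. We show that $A_2^\eta$ is attainable with $q=a\,y_0!$, which is a contradiction.

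Fix $L$ and put $n_j=a+qj$ for $1\le j\le L$. These numbers lie in $C$ and have $y_0$-smooth part $s$. Since $\Gamma(\theta)$ is a group, there are pairwise coprime $n_L$-rough numbers $m_j$ such that $\theta(n_jm_j)$ is within $\eta/2$ of $(c_0,1)$. Take $y$ large, and let $C'$ be the class given by Lemma~\ref{l:crt}. Then $C'+n_j\subset C$ for all $j$. Divide $\T$ into $J$ arcs of diameter at most $\eta/2$, and consider three conditions on $r\in\Zh$:
\begin{enumerate}[(i)]
\item $r\in C'$;
\item no prime $p>y$ dividing $d_i$ divides any $r+n_j$;
\item the $L$ numbers $\prod_{p\mid e_i,\ p\nmid d_i,\ p>y}b_p(\nu_p(r+n_j))$ lie in a single arc.
\end{enumerate}
They involve disjoint sets of primes, so they are independent. If $y\ge2L$, the probability of (ii) is $\prod_{p\mid d_i,\,p>y}(1-L/p)\ge\exp(-L)$.

For $p>y$, the law of $(\nu_p(r+n_j))_j$ is within $O(L^2/p^2)$, in total variation, of the law of $L$ independent copies of $\nu_p(r)$. By H\"older's inequality, $L$ independent identically distributed points fall into a single arc with probability at least $J^{1-L}$. Thus (iii) has probability at least $J^{1-L}-O(L^2/y)$. This exceeds $J^{1-L}/2$ for a choice of $y$ which does not depend on $i$.

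So (i)--(iii) hold on a set whose measure is bounded below independently of $i$. For large $i$ and $r$ in this set, there is $c\in\T$ with
$$|\beta_{d_i}(r+n_j)-1|\le\eta,\qquad|\beta_{e_i}(r+n_j)-c|\le\eta\qquad(1\le j\le L).$$
By the choice of $(v_i,d_i)$, for large $i$ a positive measure set of such $r$ also satisfies $\Psi(v_i(r+n_j))\beta_{d_i}(r+n_j)\notin A_1^\eta$ for all $j$. Then $\Psi(v_i(r+n_j))\notin A_1$. By \eqref{inA}, for a.e.\ such $r$ these values lie in $A_2$, whence
$$\ov c\,\Psi_{v_i}(r+n_j)\in A_2^\eta\qquad(1\le j\le L).$$
By Lemma~\ref{l:closed}, these are values of a point of $\cx$. As $q$ does not depend on $L$, the set $A_2^\eta$ is attainable.
\end{proof}

\noindent
{\em Proof of Proposition~\ref{p:split}.}
Fix $L$. We prove by induction on $\ell=0,\dots,L$ that there are a squarefree $d_0$ and $v_0\in\mathcal V\cap d_0\Zh^\times$ such that, for a positive measure set of $r\in C_0$,
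\beq\label{induction}
\begin{array}{ll}
\Psi_{v_0}(r+q_0j)\in A_1^\eta&\text{for }1\le j\le\ell,\\[2pt]
r+q_0j\text{ is coprime to }d_0&\text{for }\ell<j\le L.
\end{array}
\eeq
The case $\ell=L$ and Lemma~\ref{l:closed} show that $A_1^\eta$ is attainable. For $\ell=0$, take $v_0=1$. Suppose that $d_0,v_0$ work for $\ell-1$. Put $k_j=q_0(j-\ell)$ and define $\vep$ by $3\vep(1+\sum_j|k_j|)=1/2$.

\medskip\noindent
{\bf Step 1.} \emph{Choice of a class.}
Apply the martingale convergence theorem at a typical point $r$ of the set given by the induction hypothesis. For a large integer $y>\max(d_0,q_0L,1/\vep)$ and $M=y!$, the class $C=r+q_0\ell+M\Zh\subset C_0$ has the following properties. For $j<\ell$, the set where $\Psi_{v_0}\notin A_1^\eta$ has relative measure less than $\vep$ in $C+k_j$. For $j\ge\ell$, all points of $C+k_j$ are coprime to $d_0$.

For $j\ne\ell$, let $E_j$ be the set of points divisible by $p^2$ for some $p>y$. If $j<\ell$, add to $E_j$ the points where $\Psi_{v_0}\notin A_1^\eta$. Then $\m(E_j\,|\,C+k_j)<2\vep$. For $z>y$, choose sets $E_j^z$, depending only on the coordinates at the primes $p\le z$, such that $\m(E_j\triangle E_j^z)\to0$ as $z\to\infty$. For large $z$ we have $\m(E_j^z\,|\,C+k_j)<3\vep$.

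Let $\delta$ be given by Lemma~\ref{l:delta} for $C$. It does not depend on $z$.

\medskip\noindent
{\bf Step 2.} \emph{A random progression.}
Put $Q=\prod_{y<p\le z}p$. Let $t$ be uniformly distributed on $C\cap Q\Zh$. Independently, let $v\in\Zh$ have independent coordinates, uniform on $1+M\Z_p$ for $p\le z$ and equal to $1$ for $p>z$. Note that $1+M\Z_p=\Z_p$ for $p>y$. Call $(t,v)$ \emph{successful} if, for some thin $d\mid Q$,
\begin{enumerate}[(1)]
\item $v\in d\Zh^\times$;
\item $\Psi(v_0t)\beta_d(t/d)\in A_1^\eta$;
\item $t+k_jv\notin E_j$ for all $j\ne\ell$.
\end{enumerate}
Suppose that $(t,v)$ is successful. Then $s=t/v$ lies in $C$, and $v_0v\in\mathcal V\cap d_0d\Zh^\times$. For $j\ne\ell$, we have $v(s+k_j)=t+k_jv$. By (3), this point is not divisible by $p^2$ for any $p\mid d$, so $s+k_j$ is coprime to $d$. Hence $s+k_j$ is coprime to $d_0d$ for $j>\ell$, while
\begin{align*}
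\Psi_{v_0v}(s+k_j)&=\Psi_{v_0}(t+k_jv)\in A_1^\eta\qquad(j<\ell),\\
\Psi_{v_0v}(s)&=\Psi(v_0t)\beta_d(t/d)\in A_1^\eta.
\end{align*}
This is \eqref{induction} for $\ell$, with $v_0v$ in place of $v_0$ and $r=s-q_0\ell$. By Fubini's theorem, it remains to show that success has positive probability.

\medskip\noindent
{\bf Step 3.} \emph{The probability of success.}
Let $P(d)$ be the probability of (1). The probability that $p^2\mid v$ for some $p$ is at most $1/y$, and so is the expectation of $\sum_{p\mid v}1/p$. By Markov's inequality,
\beq\label{thin}
\sum_{d\mid Q,\ d\text{ thin}}P(d)\ge1-3/y\ge1-3\vep.
\eeq

Fix a thin $d\mid Q$. Let $v_1\in Q\Zh^\times$ have coordinate $p$ at each $p\mid Q$ and $1$ elsewhere. We can write $t=v_1r$ with $r$ uniform on $C$. The number in (2) is then $\Psi(v_0v_1r)\beta_d(r)$, and $v_0v_1\in\mathcal V$. By Lemma~\ref{l:delta}, condition (2), which depends on $t$ alone, has probability at least $\delta$.

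Next put $R_d=\{r\in\Zh\colon\gcd(r,Q)=d\}$, so that $P(d)=\m(R_d)\varphi(d)/d$. Fix any $t$ and $j\ne\ell$, and condition on (1). The coordinates of $t+k_jv$ at the primes $p\le z$ are independent. Since $Q\mid t$ and $|k_j|<y$, they are uniform on
$$t+k_j+k_jM\Z_p\quad(p\le y),\qquad\Z_p^\times\quad(p\mid Q/d),\qquad t+p\Z_p^\times\quad(p\mid d).$$
The product of these sets lies in the projection of $(C+k_j)\cap R_d$, where it has relative measure $\varphi(d)/(d|k_j|)$. Therefore, for every $t$,
$$\Pr\big(v\in d\Zh^\times,\ t+k_jv\in E_j^z\ \big|\ t\big)\le|k_j|\,\m(E_j^z\cap R_d\,|\,C+k_j).$$
It follows that the probability of (1), (2) and (3), with $E_j^z$ in place of $E_j$, is at least
$$\delta\Big(P(d)-\sum_{j\ne\ell}|k_j|\,\m(E_j^z\cap R_d\,|\,C+k_j)\Big).$$
The sets $R_d$ are disjoint. Summing over thin $d\mid Q$ and using \eqref{thin}, we obtain at least $\delta(1-3\vep-3\vep\sum_j|k_j|)=\delta/2$.

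Finally, without any conditioning, $t+k_jv$ is uniform on $C+k_j$. Indeed, $v$ makes it uniform at the primes dividing $Q$, and $t$ does so at all other primes. Replacing the sets $E_j^z$ by $E_j$ thus costs at most $\sum_{j\ne\ell}\m(E_j\setminus E_j^z\,|\,C+k_j)$. This is less than $\delta/2$ for large $z$, so success has positive probability. \qed

\subsection{End of the proofs}
The whole circle is attainable. By Proposition~\ref{p:split}, whenever a closed arc is attainable, so is an arc of length arbitrarily close to half of its length. Hence for every $\eta>0$ there are $q_0\in\N$ and $(x,r)\in\cx$ with
\beq\label{flat}
|x(q_0j)-x(0)|<\eta\quad\text{for all }j\in\Z.
\eeq

\noindent
{\em Proof of Theorem~\ref{t:runs}.}
Use Example~\ref{e:families}(ii) and $\eta=\vep/4$. By \eqref{flat} and the definition of $\cx$, for each $L$ the set of $n\equiv r\bmod q_0$ with $|f(n+q_0j)-f(n)|<\eta$ for $0\le j\le L$ is non-negligible. These sets decrease with $L$. Split them according to the position of $f(n)$ among finitely many short arcs. We find $w\in\T$ such that all the sets
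$$B_L=\{n\equiv r\bmod q_0\colon|f(n+q_0j)-w|<2\eta\text{ for }0\le j\le L\}$$
are non-negligible.

Fix $a\in B_0$ and put $q=aq_0$. The numbers $a(qk+1)$ form a progression of difference $a^2q_0$ inside $r\bmod q_0$. For large $n\in B_{a^2L}$, let $k$ be the largest integer with $a(qk+1)\le n$. By multiplicativity,
$$|f(a)f(q(k+j)+1)-w|<2\eta\qquad(1\le j\le L).$$
Since $|f(a)-w|<2\eta$, we get $|f(q(k+j)+1)-1|<\vep$. As $k=n/(aq)+O(1)$, these $k$ form a non-negligible set. \qed

\medskip\noindent
{\em Proof of Theorem~\ref{t:col}.}
Identify the colours with distinct points of $\T$, take $\eta$ smaller than their mutual distances, and use Example~\ref{e:families}(iii). Choose $a\in\N$ with $a\equiv r\bmod q_0$. By \eqref{flat}, for each $L$ there are $d$ and a large $n\equiv a\bmod q_0$ such that the numbers $d(n+q_0j)$, $0\le j\le aL$, have one colour. They include $da(q_0k+1)$ for $L$ consecutive values of $k$. \qed

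\section{Uniformly recurrent case -- proofs of Theorems~\ref{t:main} and~\ref{t:min}}
We first pass from almost syndetic returns to returns along a whole progression. The general form below treats both theorems at once, and it also covers additive functions.

\begin{Prop}\label{p:lca}
Let $A$ be a locally compact abelian group and let $f:\N\to A$ be multiplicative. Suppose that $\{n\colon f(qn+1)\in V\}$ is almost syndetic for every $q$ and every neighbourhood $V$ of $1$. Then for every such $V$ there is $q$ with $f(qn+1)\in V$ for all $n\ge0$.
\end{Prop}
\begin{proof}
First let $A=\T$. Given $\vep>0$, take $q$ from Theorem~\ref{t:runs}, and let $b\equiv1\bmod q$. Consider the numbers $b(bqk+1)$ with $|f(bqk+1)-1|<\vep$. They have the form $qn+1$, with $n$ running over an almost syndetic set $E$. For some $L$, the set of $n$ with $E\cap\{n+1,\dots,n+L\}=\emptyset$ is negligible. So $E$ meets one of the runs from Theorem~\ref{t:runs}. For the corresponding $k$ we have $|f(b)f(bqk+1)-1|<\vep$, and hence $|f(b)-1|<2\vep$.

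In general, suppose that the conclusion fails for $V$. Choose $n_i\equiv1\bmod i!$ with $f(n_i)\notin V$. For each character $\psi$ of $A$, the first case applies to $\psi\circ f$ and gives $\psi(f(n_i))\to1$. Let $\phi$ be a continuous positive definite function supported in $V$ with $\phi(1)=1$. Bochner's theorem and dominated convergence give $\phi(f(n_i))\to1$, a contradiction.
\end{proof}

\noindent
{\em Proof of Theorems~\ref{t:main} and~\ref{t:min}.}
Give $\C$ the discrete topology for the first theorem and the usual topology for the second. In either case $\C^*$ is a locally compact group, and $V$ will denote an open neighbourhood of $1$ in it. We add one more condition:
\beq\label{cont}
f(n_i)\to1\quad\text{whenever $n_i\in\N$ and $n_i\to1$ in }\Zh.
\eeq
The implications (d)$\Rightarrow$(a)$\Rightarrow$(b) are immediate.

(b)$\Rightarrow$(c). Let $g$ be the sequence in (b). It is nonzero on a syndetic set, so $f(a)=g(a)\ne0$ for some $a$. By Lemma~\ref{l:power}, the set $\{n\colon g(a+a^2qn)\in g(a)V\}$ is syndetic. Since
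\beq\label{scale}
f(a+a^2qn)=f(a)f(aqn+1),
\eeq
the set $\{n\colon f(aqn+1)\in V\}$ is almost syndetic. This gives (c).

(c)$\Rightarrow$\eqref{cont}. Suppose that $f$ vanishes at powers of infinitely many primes. Then for each $L$ the Chinese remainder theorem gives a residue class of $n$ with $f(n+1)=\dots=f(n+L)=0$, contrary to (c). So there are only finitely many such primes. Redefine $f$ to be $1$ at all their powers. This affects neither (c) nor \eqref{cont}, and Proposition~\ref{p:lca} now applies with $A=\C^*$.

\eqref{cont}$\Rightarrow$(e). We adapt the argument of \cite[Section~1]{KKL}. Let $n_i$ and $n_i'$ be positive integers tending to $u\in\Zh^\times$. By Dirichlet's theorem, choose $m_i\to u^{-1}$ with $m_i$ coprime to $n_in_i'$. Both $f(n_i)f(m_i)$ and $f(n_i')f(m_i)$ tend to $1$, so $f(n_i)/f(n_i')\to1$. This holds for any two such sequences. Hence $(f(n_i))$ is eventually a Cauchy sequence in the group $\C^*$, and its limit $\chi(u)\in\C^*$ depends only on $u$.

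A diagonal argument shows that $\chi$ is continuous. Choosing coprime approximants shows that it is a homomorphism. As $\C^*$ has no small subgroups, $\chi$ has open kernel, so it is given by a Dirichlet character. If $n_i$ is $i$-rough, all limit points of $(n_i)$ in $\Zh$ are units, and therefore $f(n_i)\ov{\chi(n_i)}\to1$. In the discrete topology this gives \eqref{exact}. In the usual one it gives \eqref{series}, by Lemma~\ref{l:series}.

(e)$\Rightarrow$(d). If $y$ is large and $n\equiv1\bmod y!$, then $n$ is $y$-rough and $\chi(n)=1$. So (e) implies \eqref{cont}, directly in the discrete case and by Lemma~\ref{l:series} in the other. Now (d) follows from \eqref{scale}. \qed

\medskip\noindent
{\em Proof of Corollary~\ref{c:liouville}.}
Every Dirichlet character equals $1$ at infinitely many primes. So $\lambda$ does not satisfy \eqref{exact} and is not uniformly recurrent. Theorem~\ref{t:runs} gives $q$ such that $(\lambda(qn+1))_n$ has arbitrarily long runs of $+1$. Fix a prime $p\equiv1\bmod q$. Taking the multiples of $p$ in these runs and dividing them by $p$, we get arbitrarily long runs of $-1$. \qed

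\section{When is $X_f$ uniquely ergodic? Proof of Theorem~\ref{t:ue}}
Recall that $f\in\cm$ is \emph{pretentious} if $\sum_p(1-\operatorname{Re}(f(p)\ov{\chi(p)}p^{-it}))/p<\infty$ for some Dirichlet character $\chi$ and real $t$. We use three more known results.

\begin{enumerate}
\item[(E)] (Delange \cite{De}.) If $\theta\in\cm$ and $\sum_p(1-\theta(p))/p$ converges, then $\theta$ has mean value $\prod_p(1-1/p)\sum_{k\ge0}\theta(p^k)p^{-k}$.
\item[(F)] (Klurman, Mangerel and Ter\"av\"ainen \cite[Theorem~1.2]{KMT}.) If $f\in\cm$ is not pretentious and $h\ge1$, then $\frac1N\sum_{n\le N}f(n)\ov{f(n+h)}$ tends to $0$ along a subsequence.
\item[(G)] (Kasjan, Klurman and Lema\'nczyk \cite[Theorem~0.5]{KKL}.) If $f\in\cm$ is pretentious and $\frac1N\sum_{n\le N}\delta_{S^nf}$ converges, then $\sum_p(1-f(p)\ov{\chi(p)})/p$ converges for some Dirichlet character $\chi$.
\end{enumerate}

Suppose first that $\|f\|_B=0$. By (E) applied to $|f|$, we have $\sum_p(1-|f(p)|)/p=\infty$. So the periodic majorant $\prod_{p\le y,\ p\|n}|f(p)|$ of $|f(n)|$ has mean tending to $0$ as $y\to\infty$. Hence the only invariant measure on $X_f$ is the Dirac measure at the zero sequence. As $f(1)=1$, the system is not minimal.

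From now on $\|f\|_B>0$. Minimality is equivalent to \eqref{series} by Theorem~\ref{t:min}. Assume \eqref{series} and put $f_y(n)=f(s)\chi(n/s)$, where $s$ is the $y$-smooth part of $n$. By Lemma~\ref{l:series}, $f_y\to f$ uniformly. For each $k$, the function $f_y$ agrees with a periodic sequence bounded by $1$ outside the multiples of the numbers $p^k$, $p\le y$. So $f$ is Weyl rationally almost periodic. That property makes the ergodic averages of each continuous function converge to a constant, uniformly along the orbit of $f$. Hence it implies unique ergodicity.

It remains to deduce \eqref{series} from unique ergodicity. Under this assumption, the limits
$$\rho(h)=\lim_{N\to\infty}\frac1N\sum_{n\le N}x(n)\ov{x(n+h)}\qquad(h\ge0)$$
exist and are the same for all $x\in X_f$. Moreover, $\rho(0)>0$.

\medskip\noindent
{\bf Step 1.} \emph{We have $\rho(h)\ne0$ for some $h\ge1$.}
Form $\cx$ from Example~\ref{e:families}(i). A weak limit point of the logarithmic averages of $\delta_{(S^nf,n)}$ is an invariant measure on $\cx$, and it gives $|x(0)|^2$ the integral $\rho(0)$. By the Krein--Milman theorem and Proposition~\ref{p:extreme}, $\cf$ contains a nonzero $\Psi$. For a.e.\ $r$, we have $(\Psi(r+j))_{j\ge1}=cx$ for some $c\in\U$ and $x\in X_f$. Choosing a typical $r$ and using the ergodic theorem, we get
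$$\int\Psi(r)\ov{\Psi(r+h)}\,d\m(r)=|c|^2\rho(h)\quad\text{for all }h\ge0.$$
In particular $c\ne0$. Translations are continuous on $L^2(\m)$, so $\rho(k!)\to\rho(0)$.

By (F), $f$ is pretentious. By (G), there is $\chi$ such that $\sum_p(1-\theta(p))/p$ converges for $\theta=f\ov\chi$.

\medskip\noindent
{\bf Step 2.} \emph{For any $\zeta_1,\zeta_2,\ldots\in\Gamma(\theta)$, the sequence $(f(j)\zeta_j)_{j\ge1}$ belongs to $X_f$.}
Put $\theta_y(n)=\prod_{p>y}\theta(p^{\nu_p(n)})$. By (E), the mean of $\theta_y$ tends to $1$ as $y\to\infty$. Since
\beq\label{real}
|\theta_y-1|^2\le2(1-\operatorname{Re}\theta_y),
\eeq
we get $\|\theta_y-1\|_B\to0$. Thus $\theta_y$ is the $\|\cdot\|_B$-limit of $\prod_{y<p\le z}\theta(p^{\nu_p(n)})$ as $z\to\infty$. By the Chinese remainder theorem, it follows that $\theta_y$ has the same mean on every class of $y$-smooth modulus.

Let $L$ exceed the modulus of $\chi$ and let $\eta>0$. Choose pairwise coprime $L$-rough numbers $m_1,\dots,m_L$ with $|\theta(m_j)-\zeta_j|<\eta$. Apply Lemma~\ref{l:crt} with $n_j=j$ and $y$ large. By \eqref{real} and the preceding paragraph, the resulting class contains $n\in\N$ with $|\theta_y(n+j)-1|<\eta$ for all $j\le L$. As $n/j+1\equiv1\bmod L!$,
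$$f(n+j)=f(j)\,\theta(n/j+1)=f(j)\,\theta(m_j)\,\theta_y(n+j).$$
This is within $2\eta$ of $f(j)\zeta_j$, which proves the claim.

\medskip\noindent
{\bf Step 3.} \emph{Conclusion.}
Let $\zeta\in\Gamma(\theta)$, and choose the $\zeta_j$ independently, each equal to $1$ or $\zeta$ with probability $1/2$. Every resulting sequence $(f(j)\zeta_j)$ has correlations $\rho(h)$. Taking expectations gives
$$\rho(h)=\Big|\frac{1+\zeta}2\Big|^2\rho(h)\quad\text{for }h\ge1.$$
By Step~1 and $|\zeta|\le1$, we obtain $\zeta=1$. So $\Gamma(\theta)=\{1\}$, and Lemma~\ref{l:series} gives \eqref{series}. \qed

\end{document}
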